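\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\avg}[1]{\langle #1 \rangle}
\newcommand{\rin}{r_{\rm in}}
\newcommand{\rout}{r_{\rm out}}
\newcommand{\din}{\delta_{\rm in}}
\newcommand{\dout}{\delta_{\rm out}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\title{Doubly Logarithmic Fluctuations for Rotor-Router Aggregation with Random Initial Rotors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Levine and Peres showed that the rotor-router aggregate of $n=\omega_d r^d$ particles in $\Z^d$ lies within distance $O(\log r)$ of the ball of radius $r$. We improve the error to $O(\log\log r)$ when the initial rotors are independent and identically distributed. In two dimensions their law is arbitrary; in higher dimensions we assume that it is centrally symmetric. We also prove a matching lower bound. In particular, for any rotor mechanism in $\Z^2$ with independent uniform initial directions, the difference between the outradius and the inradius is almost surely of exact order $\log\log r$.
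\end{abstract}

\section{Introduction}

A \emph{rotor configuration} $\rho$ assigns to each site $x\in\Z^d$ an ordering $\rho_x$ of the $2d$ directions $\pm e_1,\ldots,\pm e_d$. Successive particles leaving $x$ use these directions in order, repeating periodically. The underlying cyclic order is the \emph{mechanism} at $x$, and the place in the cycle where $\rho_x$ begins is the \emph{initial position} of the rotor. In Propp's \emph{rotor-router aggregation}, $n$ particles are released one at a time from the origin $o$, and each follows the rotors until it finds an empty site, where it stays. Write $A_n$ for the set of occupied sites, and define $r$ by $n=\omega_d r^d$, where $\omega_d$ is the volume of the unit ball. Let $B_r=\{x\in\Z^d : |x|<r\}$, and let
\[ \rin=\min_{x\notin A_n}|x|, \qquad \rout=\max_{x\in A_n}|x| \]
be the inradius and outradius of the aggregate.

Levine and Peres \cite{LP09} proved that $\rin\geq r-O(\log r)$ and $\rout\leq r+O(r^{1-1/d}\log r)$ for every rotor configuration. They later sharpened the outer bound \cite[Theorem~4.1]{LP17}, obtaining
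\begin{equation}\label{logbound}
B_{r-C\log r}\subset A_n\subset B_{r+C\log r}
\end{equation}
for every configuration, with $C$ depending only on $d$.

Independent random initial rotors have been studied since the work of Priezzhev et al.\ \cite{PDDK}; see \cite{BP} for recent results on a single walker. To our knowledge, no bound better than \eqref{logbound} has been proved for aggregation in this setting. Our main result replaces the logarithm by an iterated logarithm. Call the law of $\rho_x$ \emph{symmetric} if it is unchanged when every direction in the ordering is replaced by its negative.

\begin{theorem}\label{main}
Let $d\geq2$, and let the orderings $\rho_x$ be independent and identically distributed. If $d\geq3$, assume that their law is symmetric. There are constants $C,n_0$ depending only on $d$, such that for $n\geq n_0$
\[ B_{r-C\log\log r}\subset A_n\subset B_{r+C\log\log r} \]
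with probability at least $1-e^{-\log^2r}$. In particular, almost surely these inclusions hold for all sufficiently large $n$.
\end{theorem}

Examples of symmetric laws are the mechanism $e_1,\ldots,e_d,-e_1,\ldots,-e_d$ with uniform initial position, and the uniform law on all $(2d)!$ orderings. The next result shows that the order of the error is optimal.

\begin{theorem}\label{lower}
Let $d\geq2$, and let the $\rho_x$ be independent and identically distributed. Suppose that all $2d$ initial positions of some mechanism have positive probability. There is a constant $c>0$ depending only on $d$, such that almost surely
\[ \rout-\rin\geq c\log\log r \]
for all sufficiently large $n$.
\end{theorem}

For comparison, in internal DLA, where the particles perform independent random walks, the error is $O(\log r)$ for $d=2$ and $O(\sqrt{\log r})$ for $d\geq3$ \cite{AG,JLS1,JLS2}. Friedrich and Levine \cite{FL} simulated a planar model in which each site draws a fresh random ordering after every full turn, and found doubly logarithmic growth of $\rout-\rin$. That model is different from ours, in which the rotors are periodic.

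As in \cite{LP09}, we compare the rotor-router odometer with that of the divisible sandpile. The displacement of the boundary is governed by a singular integral of the errors left by incomplete rotor turns. Each dyadic scale contributes $O(1)$, which accounts for \eqref{logbound}. We find cancellation among the scales. Below $\sqrt r$, all the scales between $H^{5/6}$ and $H$ together contribute $O(1)$. Above $\sqrt r$, the errors average out, by reflection symmetry or, in the plane, by a hodograph transformation.

Several of the tools are borrowed. The last step of the outer estimate follows \cite{JLS1,LP17}. Taking a maximum of translates is familiar from the theory of plane-like minimizers \cite{CL}, and periodic patterns with quadratically growing odometers from the abelian sandpile \cite{LPS}. We use discrete forms of the div-curl lemma of Murat and Tartar \cite{Murat} and of Minty's monotonicity method \cite{Minty}.

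Section~\ref{sec:basic} contains deterministic estimates. Sections~\ref{sec:small} and~\ref{sec:large} treat the scales below and above $\sqrt r$. We prove Theorem~\ref{main} in section~\ref{sec:shape} and Theorem~\ref{lower} in section~\ref{sec:lower}.

\section{Basic Estimates}\label{sec:basic}

Throughout, $r$ is large. Constants $c,C>0$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $d$. We write $\hat x=x/|x|$, and $B(x,s)$ for a Euclidean ball. The lattice gradient is $\nabla f(x,y)=f(y)-f(x)$, and $\Delta f(x)=\frac1{2d}\sum_{y\sim x}\nabla f(x,y)$. Derivatives on $\R^d$ are denoted by $\partial$. The results of this section hold for every rotor configuration.

Let $N_x^e(k)$ be the number of steps in direction $e$ among the first $k$ departures from $x$. It extends to a nondecreasing function of $k\in\Z$ satisfying
\begin{equation}\label{counts}
N_x^e(k+2d)=N_x^e(k)+1,\qquad \floor{k/2d}\leq N_x^e(k)\leq\floor{k/2d}+1.
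\end{equation}
The \emph{stack Laplacian} \cite{FL} of $U:\Z^d\to\Z$ is
\[ \Delta_\rho U(x)=\sum_e N_{x-e}^e(U(x-e))-U(x). \]
It does not change if we add to $U$ an affine function with coefficients in $2d\Z$. Put $\beta^e(x)=N_x^e(U(x))-U(x)/2d$, so that $|\beta^e|\leq1$. If $U$ or $\zeta$ has finite support, then
\begin{equation}\label{weak}
\sum\zeta\,\Delta_\rho U=\sum U\Delta\zeta+\sum_{x,e}\beta^e(x)\nabla\zeta(x,x+e).
\end{equation}
The \emph{odometer} $u(x)$ is the number of departures from $x$ during the formation of $A_n$. It vanishes off $A_n$, and $\Delta_\rho u=1_{A_n}-n\delta_o$. Taking $U=u$, we define the \emph{bias} $b(x)=\sum_e\beta^e(x)e$. This is the sum of all steps taken from $x$. It is bounded and vanishes off $A_n$.

Let $g$ be the Green's function of simple random walk (the negative of the potential kernel if $d=2$), so that $\Delta g=-\delta_o$. By \cite{FU,Uchiyama}, $g=\Gamma+O(|x|^{-d})$ for a radial function $\Gamma$ with $\partial\Gamma(x)=-\frac2{\omega_d}x|x|^{-d}$. We use the standard interior estimate
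\begin{equation}\label{interior}
|\nabla f(x,y)|\leq Cs^{-1}\max_{B(x,s)}|f|+Cs\max_{B(x,s)}|\Delta f|,\qquad s\geq2;
\end{equation}
see \cite[Theorem~1.7.1]{Lawler} for harmonic $f$, from which the general case follows by subtracting a Green potential. It shows that $\nabla(g-\Gamma)=O(|x|^{-d-1})$. Hence the $j$th differences of $g$ are $O((1+|x|)^{2-d-j})$ for $j=1,2,3$. Define
\[ \gamma(x)=|x|^2-r^2+n\big(\Gamma(x)-\Gamma(re_1)\big). \]
For $0\leq s=r-|x|\leq r/2$ we have $\gamma(x)=ds^2+O(s^3/r)$. The matrix
\begin{equation}\label{hessian}
Q(x):=\frac{\partial^2\gamma(x)}{2d}=\frac1d\Big(I-\frac{r^d}{|x|^d}\big(I-d\hat x\hat x^T\big)\Big)
\end{equation}
has trace $1$.

Besides \eqref{logbound}, we need two results of Levine and Peres.
\begin{itemize}
\item[(A)] \cite[Theorem~3.3 and its proof]{LP09}. The divisible sandpile of mass $n$ has odometer $\bar u\geq0$ and final mass $0\leq\nu\leq1$, with $\Delta\bar u=\nu-n\delta_o$. Here $\nu=1$ on $B_{r-C}$, and $\nu=\bar u=0$ off $B_{r+C}$. Moreover $\bar u=\gamma+O(1)$ for $r/3\leq|x|\leq r$.
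\item[(B)] \cite[Proposition~4.2]{LP17}. If $x\in A_n$ and $s<|x|$, then $\#(A_n\cap B(x,s))\geq cs^d$.
\end{itemize}

Let $w=u-\bar u$ and $\mu=\nu-1_{A_n}$. Fix $\Lambda=C\log r$ so that $\mu$ is supported where $||y|-r|\leq\Lambda$, and $w=0$ off $B_{r+\Lambda}$. Taking $\zeta=g(\cdot-x)$ in \eqref{weak} gives
\begin{equation}\label{rep}
w=v+g*\mu,\qquad v(x)=\sum_{y,e}\beta^e(y)\big(g(y+e-x)-g(y-x)\big).
\end{equation}
A shell $\mathcal S_j=\{y\in\Z^d : j\leq|y|<j+1\}$ has $O(s^{d-1})$ sites in any ball of radius $s\geq1$. So for $|x|,j\leq2r$,
\begin{equation}\label{shell}
\sum_{y\in\mathcal S_j}(1+|x-y|)^{-k}\leq
\begin{cases} Cr, & k=d-2,\\ C\log r, & k=d-1,\\ C/(1+||x|-j|), & k=d.\end{cases}
\end{equation}
From \eqref{rep} and \eqref{shell} we obtain
\begin{equation}\label{crude}
|v|\leq Cr,\qquad |\nabla w|\leq C\log^2r.
\end{equation}

For $r/2\leq|z|\leq2r$ and $1\leq H\leq r$, let
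\[ T_H(z)=\sum_{|y-z|\geq H}\partial^2\Gamma(y-z)\,b(y). \]
The central object of the paper is the radial component
\begin{equation}\label{sigma}
\sigma_H(z)=\hat z\cdot T_H(z)=\sum_{|y-z|\geq H}b(y)\cdot K_z(y),\qquad
K_z(y)=\frac2{\omega_d}\,\frac{d(\theta\cdot\hat z)\theta-\hat z}{|y-z|^d},
\end{equation}
where $\theta=(y-z)/|y-z|$.

\begin{lemma}\label{slow}
We have $|T_H(z)|\leq C\log(8r/H)$ and $|\sigma_H(z)-\sigma_{H'}(z)|\leq C(1+|\log(H/H')|)$. If $z$ moves by $O(H)$, then $T_H(z)$ and $\sigma_H(z)$ change by $O(1)$.
\end{lemma}

\begin{proof}
Each dyadic annulus about $z$ contributes $O(1)$. When $z$ moves by $O(H)$, the terms of $T_H$ with $|y-z|\geq CH$ change by $O(H|y-z|^{-d-1})$, and $\hat z$ changes by $O(H/r)$.
\end{proof}

In the next two lemmas, $g,v,w$ are extended to $\R^d$ by multilinear interpolation. This preserves \eqref{rep}, and the estimate $g=\Gamma+O(|x|^{-d})$ for $|x|\geq1$.

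\begin{lemma}\label{affine}
If $x,x'\in B(z,20H)$, then $v(x)-v(x')=(x'-x)\cdot T_H(z)+O(H)$.
\end{lemma}

\begin{proof}
It suffices to treat lattice points $x,x'$ within $O(H)$ of $z$. The sites with $|y-z|\leq CH$ contribute $O(H)$ to both sides. By Taylor's theorem and the bound on $\nabla(g-\Gamma)$, any other site contributes
\[ (x'-x)\cdot\partial^2\Gamma(y-z)b(y)+O(H^2|y-z|^{-d-1}) \]
to the left side. The errors sum to $O(H)$.
\end{proof}

\begin{lemma}\label{inside}
Let $|z|=r$ and $1\leq H\leq\sqrt r$, and let $x\in B(z,5H)$ be a site with $s=r-|x|\geq C$. Then
\[ w(x)\geq2s\,\sigma_H(z)-C(H+\log\Lambda). \]
If also $s\geq3\Lambda$ and $H\geq\Lambda^2$, then $w(x)=2s\,\sigma_H(z)+O(H)$.
\end{lemma}

\begin{proof}
We use the method of images. Let $x^*=r^2x/|x|^2$ and $\kappa=(r/|x|)^{d-2}=1+O(s/r)$, and put
\[ G(y)=\Gamma(y-x)-\Gamma\big(\tfrac{|x|}r(y-x^*)\big)=\Gamma(y-x)-\kappa\Gamma(y-x^*)+\kappa', \]
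where $\kappa'=O(1)$ is a constant. Let $\widetilde G$ be the last expression with $g$ in place of $\Gamma$. Since $\sum\mu=0$, equation \eqref{rep} gives
\[ w(x)-\kappa w(x^*)=v(x)-\kappa v(x^*)+\sum\mu\widetilde G. \]
As $x^*-x=2s\hat z+O(H^2/r)$, Lemma~\ref{affine} and \eqref{crude} show that $v(x)-\kappa v(x^*)=2s\sigma_H(z)+O(H)$. Also $w(x^*)\geq0$, since $\bar u$ vanishes near $x^*$, and $w(x^*)=0$ if $s\geq3\Lambda$.

It remains to estimate $\sum\mu\widetilde G$. The identity
\[ \frac{|x|^2}{r^2}|y-x^*|^2-|y-x|^2=\frac{(r^2-|x|^2)(r^2-|y|^2)}{r^2} \]
shows that $G(y)$ has the sign of $r-|y|$, and that $|G(y)|\leq Cs\,||y|-r|\,|x-y|^{-d}$ when $||y|-r|\leq s/2$. By \eqref{shell},
\begin{equation}\label{layer}
\sum_{||y|-r|\leq m}|G(y)|\leq Cm^2,\qquad 1\leq m\leq s/2.
\end{equation}
By (A), $\mu G\geq0$ outside a shell of bounded width about the sphere of radius $r$, and by \eqref{layer} that shell contributes $O(1)$. By \eqref{shell}, replacing $\widetilde G$ by $G$ at sites of distance at least $1$ from $x$ and $x^*$ costs $O(\log\Lambda)$. At the $O(1)$ remaining sites $\mu\widetilde G\geq-C$, since $g$ is bounded above. This proves the first claim. For the second, use \eqref{layer} with $m=\Lambda$.
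\end{proof}

Write $\din=(r-\rin)_+$ and $\dout=(\rout-r)_+$, and let $\mu_\pm$ be the positive and negative parts of $\mu$.

\begin{lemma}\label{outside}
Let $z$ be a site with $r+\dout+C\leq|z|\leq2r$, and let $P_z(y)=\frac2{\omega_d}\,\hat z\cdot(z-y)\,|z-y|^{-d}$. Then
\[ \sigma_1(z)=\sum\mu_-P_z-\sum\mu_+P_z+O(1). \]
All terms in these sums are nonnegative. The first sum is $O(1+\dout)$ and the second is $O(1+\din)$.
\end{lemma}

\begin{proof}
Near $z$ we have $w=0$, so $v=-g*\mu$. Lemma~\ref{affine}, applied with $H=1$ at the points $z\pm e_i$, gives $T_1(z)=\sum_y\mu(y)\partial\Gamma(z-y)+O(1)$. This proves the formula. For $|y|<|z|$ we have
\[ 0<\hat z\cdot(z-y)\leq|z|-|y|+\frac{|z-y|^2}{2|z|}, \]
so by \eqref{shell} each shell $\mathcal S_j$ contributes $O(1)$ to either sum. Finally, $\mu_-$ is supported on $O(1+\dout)$ shells, and $\mu_+$ on $O(1+\din)$ shells.
\end{proof}

\section{Small Scales}\label{sec:small}

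From now on the $\rho_x$ are independent and identically distributed. The aim of this section is the following estimate, which needs no symmetry.

\begin{prop}\label{smallscales}
If $|z|=r$, then $|\sigma_1(z)-\sigma_{\sqrt r}(z)|\leq C\log\log r$ with probability at least $1-e^{-2\log^2r}$.
\end{prop}

Independence enters through the next lemma. It says that several events, none of them too unlikely, can be realized by nearly identical configurations.

\begin{lemma}\label{copies}
Let $D\subset\Z^d$ be finite, and let $E_1,\ldots,E_m$ be sets of configurations, each of probability at least $e^{-\lambda}$, where $\lambda>\log m$. There are $\rho^i\in E_i$ and a set $S$ of at most $m\sqrt{2\lambda\,\#D}$ sites, such that $\rho^1,\ldots,\rho^m$ agree on $D-S$.
\end{lemma}

\begin{proof}
Let $f_i(\rho)$ be the least number of sites of $D$ at which $\rho$ differs from a member of $E_i$. The bounded differences inequality \cite{McD} says that $\PP(\pm(f_i-\EE f_i)\geq t)\leq e^{-2t^2/\#D}$. Since $f_i=0$ on $E_i$, we get $\EE f_i\leq\sqrt{\lambda\,\#D/2}$, and hence $\PP(f_i>\sqrt{2\lambda\,\#D})\leq e^{-\lambda}<1/m$. So some $\rho$ has $f_i(\rho)\leq\sqrt{2\lambda\,\#D}$ for all $i$.
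\end{proof}

\begin{lemma}\label{jump}
There is a constant $K$ depending only on $d$, such that for $|z|=r$, $\log^6r\leq H\leq\sqrt r$ and $h=H^{5/6}$,
\[ \PP\big(|\sigma_h(z)-\sigma_H(z)|>K+1\big)\leq Ce^{-\sqrt H}\log r. \]
\end{lemma}

\begin{proof}
For an integer $\alpha=O(\log r)$, let $E$ be the event that $|\sigma_H(z)-\alpha|\leq1$ and $\sigma_h(z)\geq\alpha+K$. We assume $\PP(E)\geq e^{-\sqrt H}$, and deduce that $K\leq C$. The idea is to place copies of $E$ along the tangent plane at $z$. The maximum of their odometers is too large along a whole hyperplane, and this is incompatible with conservation of mass.

Let $t(x)=r-x\cdot\hat z$ and $t_0=\log^2r$. Put $q=dt^2+2\alpha t$, so that $\Delta q=1$. On $B(z,5H)$ we have $r-|x|=t+O(1)$, since $H\leq\sqrt r$. For $\rho\in E$ and $x\in B(z,5H)$ with $t(x)\geq t_0/2$, we claim that
\begin{equation}\label{three}
\begin{aligned}
|u-q|&\leq CH &&\text{always},\\
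|u-q|&\leq Ch &&\text{if } t\leq2t_0,\\
u-q&\geq2Kt-Ch &&\text{if } x\in B(z,5h).
\end{aligned}
\end{equation}
Indeed $\bar u=dt^2+O(t)$ by (A). The first and third lines follow from Lemma~\ref{inside} at scales $H$ and $h$. The second holds because $|w|\leq C\log^4r\leq h$ there, by \eqref{crude}.

Take an $h$-net of the ball of radius $H$ in the hyperplane $z^\perp$, and round its points to lattice vectors $a_1,\ldots,a_m$, where $m\leq CH^{(d-1)/6}$. Let $D$ be the set of sites in $B(z,2H)$ with $t\geq t_0-2$. Apply Lemma~\ref{copies} to the translates of $E$ by the $a_i$. We obtain configurations $\rho^i$ agreeing on $D-S$, where $\#S\leq CmH^{d/2+1/4}$, and odometers $u_i$ satisfying \eqref{three}, such that
\[ U_i=u_i(\cdot-a_i)+2dk_i \]
solves $\Delta_{\rho^i}U_i=1$ on $D$ for any integer $k_i$.

Call $y\in S$ a \emph{tie} if $\floor{U_i(y)/2d}=\floor{U_j(y)/2d}$ for some $i\neq j$. If the $k_i$ are independent and uniform in $\{0,\ldots,\floor h\}$, the expected number of ties is at most $m^2\#S/h\leq CH^{d-13/12}$. Fix a choice with at most $H^{d-1}$ ties.

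Let $V=\max_iU_i$, let $i(x)$ be an index attaining the maximum at $x$, and put $\rho^*_x=\rho_x^{i(x)}$. For neighbors $x,y\in D$, compare the number of particles sent from $y$ to $x$ under $(\rho^{i(y)},U_{i(y)})$ with the number sent under $(\rho^{i(x)},U_{i(x)})$. If $y\notin S$, the first is at least the second, by monotonicity of $N_y^e$. By \eqref{counts}, the same holds if $y\in S$ is not a tie, while at a tie it fails by at most $1$. So if $x$ and its neighbors lie in $D$, then
\begin{equation}\label{subsol}
\Delta_{\rho^*}V(x)\geq1-\#\{\text{ties adjacent to }x\}.
\end{equation}
Let $f=V-q$. Since $a_i\cdot\hat z=O(1)$, we have $q(\cdot-a_i)-q=O(t)$ on $D$. Thus \eqref{three} gives $|f|\leq CH$ on $D$. On $B(z,H)$ it also gives
\begin{equation}\label{twolayers}
|f|\leq Ch \ \text{ if } |t-t_0|\leq1,\qquad f\geq(K-C)h\ \text{ if } |t-h|\leq1,
\end{equation}
because in the second case $x-a_i\in B(z,5h)$ for some $i$.

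Let $0\leq\chi\leq1$ be a smooth cutoff supported in $B(z,H)$ and equal to $1$ on $B(z,H/2)$, with $|\partial^j\chi|\leq CH^{-j}$ for $j=1,2$. Let $\psi=(t-t_0)_+-(t-h)_+$ and $\zeta=\chi\psi$. Then $0\leq\zeta\leq h$ and $\sum|\nabla\zeta|\leq ChH^{d-1}$. Since $\sum\zeta=\sum q\Delta\zeta$, equations \eqref{weak} and \eqref{subsol} give
\[ \sum f\Delta\zeta\geq-ChH^{d-1}. \]
By the product rule, $\sum|\Delta\zeta-\chi\Delta\psi|\leq ChH^{d-2}$. As $|f|\leq CH$, it follows that
\[ \sum f\chi\,\Delta(t-h)_+\leq\sum f\chi\,\Delta(t-t_0)_++ChH^{d-1}. \]
For $\tau\in\{t_0,h\}$, the function $\Delta(t-\tau)_+$ is nonnegative and supported where $|t-\tau|\leq1$. Summing second differences along lattice lines shows that $\sum\chi\Delta(t-\tau)_+\asymp H^{d-1}$. Now \eqref{twolayers} gives $K\leq C$.

If the condition $\sigma_h(z)\geq\alpha+K$ is replaced by $\sigma_h(z)\leq\alpha-K$, the same proof applies with $V=\min_iU_i$ and the one-sided inequalities reversed. So for large $K$ both events have probability less than $e^{-\sqrt H}$. Summing over $\alpha$ completes the proof.
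\end{proof}

\begin{proof}[Proof of Proposition~\ref{smallscales}]
Apply Lemma~\ref{jump} at the scales $H_0=\sqrt r$, $H_{j+1}=H_j^{5/6}$, until $H_j<\log^6r$. This takes $O(\log\log r)$ steps. By Lemma~\ref{slow}, the remaining scales contribute $O(\log\log r)$.
\end{proof}

\section{Large Scales}\label{sec:large}

\begin{prop}\label{largescales}
Suppose that the law of $\rho_x$ is symmetric, or that $d=2$. If $|z|=r$, then $|\sigma_{\sqrt r}(z)|\leq C\log\log r$ with probability at least $1-e^{-2\log^2r}$.
\end{prop}

In this section we use the parameters
\[ L=\log^2r,\qquad\Theta=\lceil\log^{40}r\rceil,\qquad\ell_j=\Theta^j\floor{\sqrt r/\Theta^3}\quad(j=0,1,2,3). \]
Write $\avg f_D$ for the average of $f$ over a lattice cube $D$, and $f^{(m)}(x)$ for its average over $x+[-m,m]^d$. Averaging $T_H(z+a)$ over $|a|_\infty\leq\ell_3$ and using Lemma~\ref{slow}, we get
\begin{equation}\label{smoothed}
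\sigma_H(z)=\sum_{|y-z|\geq H}b^{(\ell_3)}(y)\cdot K_z(y)+O(1),\qquad\sqrt r\leq H\leq r.
\end{equation}
We will determine $b^{(\ell_3)}$ to within $O(1/\log r)$ at most sites.

\subsection{Monotonicity}

We identify an antisymmetric function $X$ on directed edges with the vector field $(X(x,x+e_i))_{i=1}^d$, and write $\Div X(x)=\sum_{y\sim x}X(x,y)$. The \emph{current} of $(\rho,U)$ is
\[ J(x,x+e)=N_{x+e}^{-e}(U(x+e))-N_x^e(U(x)). \]
Then $\Div J=\Delta_\rho U$, and $R=\nabla U/2d-J$ is given by $R(x,x+e)=\beta^e(x)-\beta^{-e}(x+e)$. Thus $R$ is bounded, and for the odometer
\begin{equation}\label{Rb}
R^{(m)}=b^{(m)}+O(1/m).
\end{equation}

Call $(X,Y)$ an \emph{$A$-pair} on a cube if $\Div X=0$, $Y$ is a gradient, and both are $O(A)$ on that cube. Write $3D$ for the cube concentric with $D$ with three times the side.

\begin{lemma}\label{divcurl}
Let $D$ be a cube of side $\ell$, and let $(X,Y)$ be an $A$-pair on $3D$. For $1\leq m\leq\ell/4$,
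\[ \avg{X\cdot Y}_D=\avg{X^{(m)}\cdot Y^{(m)}}_D+O(A^2m/\ell). \]
\end{lemma}

\begin{proof}
Since $\Div X=0$, summation by parts leaves only boundary terms, so for any $f$
\begin{equation}\label{parts}
|\avg{X\cdot\nabla f}_D|\leq CA\max|f|/\ell.
\end{equation}
Write $Y=\nabla W$. For $|a|_\infty,|a'|_\infty\leq m$ we have $W(\cdot+a')-W(\cdot+a)=O(Am)$. Hence $\avg{X(\cdot+a)\cdot Y(\cdot+a')}_D$ is within $O(A^2m/\ell)$ of $\avg{X\cdot Y}_{D+a}$, and so of $\avg{X\cdot Y}_D$. Average over $a$ and $a'$.
\end{proof}

Taking $m=\floor{\ell/\Theta}$ gives the following consequence.
\begin{itemize}
\item[(T)] If $\ell\geq\Theta^2$ and $(X,Y)$ is a sum of two $L$-pairs, then translating one of them by $O(\ell/\Theta^2)$ changes $\avg{X\cdot Y}_D$ by $O(L^2/\Theta)$.
\end{itemize}

The next lemma compares two solutions whose rotor configurations may be unrelated.

\begin{lemma}\label{monotone}
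Let $D$ be a cube of side $\ell\geq\Theta^4$, and let $q$ be a quadratic polynomial with $\tr\partial^2q=1$. Let $(\rho_1,U_1)$ and $(\rho_2,U_2)$ be random, with any joint law, and with currents $J_1,J_2$. Suppose that each $\rho_i$ restricted to $D$ has the same law as $\rho$, and that surely
\[ \Delta_{\rho_i}U_i=1,\qquad\nabla(U_i/2d-q)=O(L)\qquad\text{on }3D. \]
Then with probability at least $1-2e^{-\Theta}$,
\[ \avg{(J_1-J_2)\cdot\nabla(U_1-U_2)}_D\geq-CL^2/\Theta. \]
\end{lemma}

\begin{proof}
Suppose first that $\rho_1$ and $\rho_2$ differ at only $O(\ell^d/\Theta)$ sites of $D$. Let $k=\floor{(U_1-U_2)/2d}$. At a site $x$ where the rotors agree, \eqref{counts} gives
\[ N_x^e(U_1(x))-N_x^e(U_2(x))\in\{k(x),k(x)+1\}. \]
On an edge between two such sites, $J_1-J_2$ therefore differs from the integer $\nabla k$ by at most $1$, so their product is nonnegative. On other edges the product is $O(L^2)$. By \eqref{parts}, replacing $k$ by $(U_1-U_2)/2d$ costs $O(L/\ell)$. This proves the inequality in this case.

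In general, $(J_i-\nabla q,\nabla(U_i/2d-q))$ is an $L$-pair. Record its averages over cubes of radius $\floor{\ell/\Theta}$, centered on a grid of mesh $\floor{\ell/\Theta^2}$ in $D$, rounded to multiples of $L/\Theta$. Call this record the \emph{profile} of $(\rho_i,U_i)$. The profile determines these averages throughout $D$ to within $O(L/\Theta)$. By Lemma~\ref{divcurl}, the two profiles determine the left side of the inequality to within $O(L^2/\Theta)$.

Let $\lambda=\Theta^{2d+1}$. There are at most $\exp(C\Theta^{2d}\log\Theta)\leq e^{\lambda/2}$ profiles. So except with probability $2e^{-\lambda/2}$, each of the two observed profiles has probability at least $e^{-\lambda}$. By Lemma~\ref{copies}, these profiles are then realized by solutions whose rotors differ at $O(\sqrt{\lambda\ell^d})=O(\ell^d/\Theta)$ sites of $D$. The first paragraph applies to those solutions.
\end{proof}

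\begin{lemma}\label{minty}
Let $(X,Y)$ be an $L$-pair on $x_0+[-4\ell_3,4\ell_3]^d$. Suppose that
\begin{equation}\label{mintyhyp}
\big((X+p)\cdot(Y+p)\big)^{(\ell_2)}(x)\geq-C\log^{-2}r
\end{equation}
for all $p\in\R^d$ and $|x-x_0|_\infty\leq\ell_3$. Then $(Y-X)^{(\ell_3)}(x_0)=O(1/\log r)$.
\end{lemma}

\begin{proof}
The choice $p=-\frac12(X+Y)^{(\ell_2)}(x)$ gives, at $x$,
\[ \tfrac14\big|(Y-X)^{(\ell_2)}\big|^2\leq(X\cdot Y)^{(\ell_2)}-X^{(\ell_2)}\cdot Y^{(\ell_2)}+C\log^{-2}r. \]
Average over $x$. By Lemma~\ref{divcurl}, the first two terms on the right cancel to within $O(L^2/\Theta)$. Now use Jensen's inequality, noting that the average of $(Y-X)^{(\ell_2)}$ is $(Y-X)^{(\ell_3)}(x_0)+O(L/\Theta)$.
\end{proof}

Only $p=O(L)$ needs to be checked in \eqref{mintyhyp}, since for larger $p$ the product is pointwise positive.

Call a site $x_0$ \emph{deep} if $r/2\leq|x_0|\leq r-10d\sqrt r$. For such a site, let $q$ be the second order Taylor polynomial of $\gamma/2d$ at $x_0$, and put
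\begin{equation}\label{FG}
F_0=J-\nabla q,\qquad G_0=\nabla(u/2d-q),
\end{equation}
where $J$ is the current of the odometer. By (A), \eqref{crude} and the bound $|\partial^3\gamma|\leq C/r$, this is an $L$-pair on $x_0+[-5\ell_3,5\ell_3]^d$. Note that $G_0-F_0=R$.

Below we apply Lemma~\ref{monotone} at most $r^C$ times, and we work on the event that all of its conclusions hold. This event has probability at least $1-2r^Ce^{-\Theta}\geq1-e^{-2\log^2r}$.

\subsection{Symmetric Laws}\label{sec:symmetric}

Call a site $x$ \emph{resonant} if the set $\{Q(x)a+k : a,k\in\Z^d,\ |a|_\infty\leq\ell_0\}$ is not $1/\Theta$-dense in $\R^d$.

\begin{lemma}\label{resonant}
There is a constant $C_1$ such that if $|z|=r$ and $\sqrt r\leq H\leq r/8$, then $B(z,H)$ contains at most $\Theta^{C_1}\sqrt r\,H^{d-1}$ resonant sites.
\end{lemma}

\begin{proof}
If $x$ is resonant, the points $Q(x)a$ have discrepancy at least $c\Theta^{-d}$ modulo $\Z^d$. By the Erd\H os--Tur\'an--Koksma inequality \cite{KN}, for any $K\geq1$ this discrepancy is at most
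\[ \frac CK+C\sum_{0<|k|_\infty\leq K}\Big|(2\ell_0+1)^{-d}\sum_{|a|_\infty\leq\ell_0}e^{2\pi i\,a\cdot Q(x)k}\Big|. \]
Take $K=C\Theta^d$ and sum the geometric series. We find $k$ with $0<|k|_\infty\leq K$ such that $Q(x)k$ is within $\tau=\Theta^C/\sqrt r$ of $\Z^d$. Since $|\partial Q|\leq C/r$, the same holds with $2\tau$ on the unit cube about $x$.

Fix $k$. By \eqref{hessian}, as $x$ moves along a ray from radius $r/2$ to radius $2r$, the point $Q(x)k$ moves along a line with speed $\asymp|k|/r$. It passes near $O(|k|)$ lattice points, and spends time $O(\tau r/|k|)$ within $2\tau$ of each. Integrating over the rays that meet $B(z,2H)$ gives volume $O(\tau rH^{d-1})$. Sum over $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{largescales}, Symmetric Case]
Let $x_0$ be deep and not resonant, and use coordinates centered at $x_0$. Write $\widetilde F_0(x,y)=F_0(-x,-y)$, and define $\widetilde G_0$ likewise. We check \eqref{mintyhyp} for $X=F_0-\widetilde F_0$ and $Y=G_0-\widetilde G_0$.

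Let $a,k\in\Z^d$ with $|a|_\infty\leq\ell_0$, and suppose $p=2\,\partial q(0)+Q(x_0)a+k$ is $O(L)$. Put
\[ \rho_1=\rho,\quad U_1(x)=u(x)+2d\,k\cdot x,\qquad(\rho_2)_x=-\rho_{a-x},\quad U_2(x)=u(a-x). \]
By symmetry, $\rho_2$ has the same law as $\rho$. Since $q(x)+k\cdot x-q(a-x)=p\cdot x+\text{const}$, Lemma~\ref{monotone} applies on cubes of radius $\ell_2$, with the polynomial $q(a-\cdot)$. Moreover
\[ \big(J_1-J_2,\ \nabla(U_1-U_2)/2d\big)=(F_0+p,G_0+p)-(\widetilde F_0,\widetilde G_0)(\cdot-a). \]
Removing the translation by (T), we obtain \eqref{mintyhyp} for this $p$. Such $p$ are $1/\Theta$-dense, so \eqref{mintyhyp} holds for all $p$.

The $i$th component of $(Y-X)(x)$ is $R_i(x)+R_i(-x-e_i)$. Lemma~\ref{minty} and \eqref{Rb} therefore give $b^{(\ell_3)}(x_0)=O(1/\log r)$.

Let $H_0=\Theta^{C_1}\sqrt r$, and consider the terms of \eqref{smoothed} with $H\leq|y-z|<2H$, where $H_0\leq H\leq r/16$. The deep nonresonant sites contribute $O(1/\log r)$. The others contribute $O(H_0/H)$, by Lemma~\ref{resonant} and because $b^{(\ell_3)}$ vanishes off $B_{r+C\sqrt r}$. Summing over dyadic $H$ gives $\sigma_{H_0}(z)=O(1)$, and Lemma~\ref{slow} completes the proof.
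\end{proof}

\subsection{Arbitrary Laws in the Plane}

Without symmetry we do not show that the mean bias is small. Instead we express it through a periodic differential equation, and show that its dependence on position is orthogonal to the kernel $K_z$. Identify $\R^2$ with $\C$. A symmetric traceless matrix $M$ acts by $M\xi=\eta\bar\xi$ for some $\eta\in\C$. We write $|M|=|\eta|$, so that $M^{-1}=|M|^{-2}M$.

\begin{lemma}\label{cell}
Let $0<\epsilon<1$ and $a(p)=p-\Phi(p)$, where $\Phi:\R^2\to\R^2$ is smooth and $\Z^2$-periodic. Suppose that $|\Phi|\leq C$, $|\partial a|\leq C/\epsilon$ and $\xi\cdot\partial a\,\xi\geq\epsilon|\xi|^2$. For each symmetric traceless $M\neq0$ there is a smooth $M^{-1}\Z^2$-periodic function $\psi$ such that $P(x)=Mx+\partial\psi(x)$ solves $\Div a(P)=0$ on $\R^2$. Writing $\avg\cdot$ for the mean over a period, we have
\[ \avg{|\partial P|^2}\leq C\epsilon^{-4}|M|^2,\qquad|\partial\psi|\leq C\epsilon^{-2}, \]
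and
\[ \phi(M):=\avg{\Phi(P)}=c_1+c_2\,\eta/\bar\eta, \]
where $c_1,c_2\in\C$ are $O(1)$ and do not depend on $M$.
\end{lemma}

\begin{proof}
The equation reads $\Div\partial\psi=\Div\Phi(P)$. It is given by a strongly monotone Lipschitz operator on periodic $H^1$ functions of mean zero, so it has a solution \cite{Minty}. This solution is smooth by elliptic regularity \cite{GT}. Differentiating gives $\Div(\partial a(P)\,\partial P_i)=0$. Testing against the periodic function $P_i-(Mx)_i$ gives the first bound. By that bound, $\oint|\partial P|\leq C\epsilon^{-2}$ on some circle about $0$ of radius between $1/|M|$ and $2/|M|$. By the maximum principle for $P_i$, the oscillation of $P$ inside this circle is $O(\epsilon^{-2})$. The circle encloses a period and $\avg{\partial\psi}=0$, so the second bound follows.

The matrix $\partial P$ is symmetric and $\tr(\partial a(P)\,\partial P)=0$, hence $\det\partial P\leq-c\epsilon^2|\partial P|^2$. Thus $\bar P$ is quasiregular. Since $P-Mx$ is bounded, $\bar P$ is proper of degree one, so it is a quasiconformal homeomorphism \cite{AIM}. Consequently $Z=P^{-1}$ lies in $H^1_{\rm loc}$, and the chain rule and change of variables formula hold for $Z$. The map $Z(p)-M^{-1}p$ is $\Z^2$-periodic, and almost everywhere
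\begin{equation}\label{hodograph}
\partial Z\text{ is symmetric},\qquad\tr\big(\partial a(p)\adj\partial Z\big)=0.
\end{equation}
The adjugate of a $2\times2$ matrix is linear in its entries, so \eqref{hodograph} is a linear system. Any solution satisfies $\det\partial Z\leq-c\epsilon^2|\partial Z|^2$. The Jacobian of a periodic $H^1$ map has mean zero, so periodic solutions are constant. It follows that $\partial Z$ depends linearly on $M^{-1}$.

Testing the equation for $\psi$ against $\partial_i\psi$ gives $\avg{\partial^2\psi\,\Phi(P)}=\avg{\partial^2\psi\,\partial\psi}=0$. Therefore
\[ M\phi(M)=\avg{\partial P\,\Phi(P)}=-|M|^2\int_{[0,1]^2}\adj(\partial Z)\,\Phi(p)\,dp. \]
The right side is a real-linear function of $M$. So $\eta\bar\phi=\bar c_1\eta+\bar c_2\bar\eta$ for some constants $c_1,c_2$. They are $O(1)$ because $\phi$ is.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{largescales}, Planar Case]
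Let $\epsilon=\log^{-4}r$, so that $L^2/\Theta\leq\epsilon^9$. By Dirichlet's approximation theorem there are an integer $1\leq m\leq\Theta^{12}$ and a symmetric matrix $Q_0$ of trace $1$, with entries in $m^{-1}\Z$, such that $|Q(z)-Q_0|\leq C/(m\Theta^6)$. Put
\[ q_0(x)=\tfrac12x\cdot Q_0x,\qquad\ell=2m\Theta^4,\qquad r_1=r/(m\Theta^6). \]
By \eqref{hessian}, $Q(y)-\frac12I$ corresponds to the complex number $r^2/(2\bar y^2)$. So $Q_0=Q(y_0)$ for a point $y_0$ with $|y_0-z|\leq Cr_1$. For $y\in B(z,2r_1)$, the matrix $M(y)=Q(y)-Q_0$ corresponds to
\begin{equation}\label{eta}
\eta(y)=\frac{r^2}2\big(\bar y^{-2}-\bar y_0^{-2}\big),\qquad|\eta(y)|\asymp\frac{|y-y_0|}r\leq\frac C{\ell\Theta^2}.
\end{equation}

\emph{Step 1: periodic solutions.} Let $\rho^*$ be the $\ell\Z^2$-periodic configuration that agrees with $\rho$ on $[0,\ell)^2$. For $p\in\ell^{-1}\Z^2$ we construct an integer function $U_p$ with $\Delta_{\rho^*}U_p=1$, such that $U_p/4-q_0-p\cdot x$ is periodic. Start from $U=4\floor{q_0+p\cdot x}$, which has this periodicity because $2m$ divides $\ell$. Then $\Delta_{\rho^*}U-1$ is an integer function of sum zero on the torus $(\Z/\ell\Z)^2$. Route a particle from a site where it is positive until the particle reaches a site where it is negative, adding the departures to $U$. This happens eventually, since rotor walk visits every vertex of a finite connected graph. Repeating this gives $U_p$. We may take $U_{p+k}=U_p+4k\cdot x$ for $k\in\Z^2$.

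Let $J_p$ be the current of $U_p$, and let $F^p=J_p-\nabla q_0$ and $G^p=\nabla(U_p/4-q_0)$. These fields are periodic, $G^p$ has mean $p$, and $\Div F^p=0$. The field $G^p-F^p$ is bounded, and the second differences of the Green's function of the torus have $\ell^1$ norm $O(\log\ell)$. Hence $G^p=p+O(\log\ell)$. Let $f(p)$ be the mean of $F^p$. Then $f(p)-p$ is bounded and $\Z^2$-periodic. By summation by parts, $F^p\cdot G^p$ has mean $f(p)\cdot p$.

For the odometer, put $F=J-\nabla q_0$ and $G=\nabla(u/4-q_0)$. Let $D$ be a square of side $\ell$ contained in $x_0+[-2\ell_3,2\ell_3]^2$, for some deep $x_0\in B(z,r_1)$. We claim that for all $p\in\ell^{-1}\Z^2$,
\begin{equation}\label{test}
\avg{(F-f(p))\cdot(G-p)}_D\geq-C\epsilon^9.
\end{equation}
By (A), \eqref{crude} and \eqref{eta}, we have $G=p_D+O(L)$ on $3D$ for a nonrandom vector $p_D$. The claim is trivial unless $p=p_D+O(L)$. In that case apply Lemma~\ref{monotone}, with the polynomial $q_0+p_D\cdot x$, to $u$ and $U_p(x+\xi)-4Q_0\xi\cdot x$, where $\xi\in m\Z^2$. This gives
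\[ \avg{(F-F^p(\cdot+\xi))\cdot(G-G^p(\cdot+\xi))}_D\geq-C\epsilon^9. \]
By (T), the same holds for all $\xi\in\Z^2$. Averaging over $\xi$ in the torus proves \eqref{test}. The same argument with $U_{p'}$ in place of $u$, and $D=[0,\ell)^2$, gives
\begin{equation}\label{fmono}
(f(p')-f(p))\cdot(p'-p)\geq-C\epsilon^9.
\end{equation}
(By periodicity, only $p'\in[0,1)^2$ need be considered.)

\emph{Step 2: smoothing.} Extend $f$ to $\R^2$ so that $f(p)-p$ is constant on the cells of the grid $\ell^{-1}\Z^2$. Since $L/\ell\leq\epsilon^9$, both \eqref{test} and \eqref{fmono} persist. Let $\bar f$ be the convolution of $f$ with a smooth even probability density at scale $\epsilon$. Then $\bar f$ satisfies \eqref{fmono}, and $|\partial^j\bar f|\leq C\epsilon^{-j}$ for $j=1,2$. Taking $|p'-p|=\epsilon^3$ gives $\xi\cdot\partial\bar f\,\xi\geq-C\epsilon|\xi|^2$. So for a suitable constant $C'$, the map
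\[ a(p)=(1-C'\epsilon)\bar f(p)+C'\epsilon p \]
satisfies the hypotheses of Lemma~\ref{cell}. Averaging \eqref{test} gives
\begin{equation}\label{testa}
\avg{(F-a(p))\cdot(G-p)}_D\geq-CL\epsilon=-C\log^{-2}r
\end{equation}
when $p=p_D+O(L)$. For all other $p$ this inequality is trivial.

\emph{Step 3: the mean bias.} Let $x_0\in B(z,r_1)$ be deep, with $|x_0-y_0|\geq\Theta^4\sqrt r$, and let $M=M(x_0)$. We show that
\begin{equation}\label{meanbias}
b^{(\ell_3)}(x_0)=\phi(M)+O(1/\log r).
\end{equation}
By Lemma~\ref{minty} and \eqref{Rb}, it suffices to check \eqref{mintyhyp} for $X=F_0+\phi(M)$ and $Y=G_0$, with $F_0,G_0,q$ as in \eqref{FG}.

Fix $p=O(L)$, and take $P,\psi$ from Lemma~\ref{cell}. By \eqref{eta}, their period $1/|M|$ lies between $c\ell\Theta^2$ and $\ell_0$. Since $q-q_0$ has the invertible Hessian $M$, we may translate $P$ and $\psi$ so that
\[ P=\partial(q-q_0)-p+\partial\psi. \]
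To pass to the lattice, first average the fields $P$ and $a(P)$ over translations by $[-\frac12,\frac12]^2$. Let $\widehat P(x,y)$ be the line integral of the first along the edge $(x,y)$, and let $\widehat a(x,y)$ be the flux of the second through the dual edge, in the direction $y-x$. Then $\widehat P$ is a lattice gradient and $\Div\widehat a=0$, so $(F-\widehat a,G-\widehat P)$ is an $\epsilon^{-2}$-pair. It differs from $(X+p,Y+p)$ by the discretizations of $\Phi(P)-\phi(M)-\partial\psi$ and $-\partial\psi$. These are periodic fields of mean zero, so their averages over squares of radius $\ell_1$ are $O(\epsilon^{-2}/\Theta)$. By Lemma~\ref{divcurl},
\[ \big((X+p)\cdot(Y+p)\big)^{(\ell_2)}(x)=\big((F-\widehat a)\cdot(G-\widehat P)\big)^{(\ell_2)}(x)+O(\epsilon^{-4}/\Theta). \]
Tile all but a fraction $O(1/\Theta)$ of $x+[-\ell_2,\ell_2]^2$ by squares $D$ of side $\ell$, and let $P_D$ be the mean of $P$ over $D$. By the Poincar\'e inequality and Lemma~\ref{cell}, the fields $\widehat P-P_D$ and $\widehat a-a(P_D)$ have root mean square
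\[ O(\ell\epsilon^{-3}|M|)=O(\epsilon^{-3}\Theta^{-2}) \]
over the tiled region. So replacing $\widehat P$ and $\widehat a$ by $P_D$ and $a(P_D)$ costs $O(\epsilon^{-5}\Theta^{-2})$. Now \eqref{testa}, applied on each tile, gives \eqref{mintyhyp}.

\emph{Step 4: cancellation.} Let $H=\Theta^4\sqrt r$. The sites excluded in Step~3 contribute $O(1)$ to the part of \eqref{smoothed} with $|y-z|<r_1$. By \eqref{eta} and Lemma~\ref{cell},
\[ \phi(M(y))=c_1+c_3\,\Omega(y-y_0)+O(r_1/r),\qquad\text{where }\Omega(\xi)=\bar\xi/\xi \]
and $c_3=O(1)$ is constant. In complex notation, \eqref{sigma} says that $\xi\cdot K_z(y)=\frac2\pi\operatorname{Re}\big(\hat z\xi/(y-z)^2\big)$. Thus \eqref{meanbias} gives
\[ \sigma_H(z)-\sigma_{r_1}(z)=\frac2\pi\operatorname{Re}\sum_{\substack{H\leq|y-z|<r_1\\|y|<r}}\hat z\,\frac{c_1+c_3\Omega(y-y_0)}{(y-z)^2}+O(1), \]
with the convention $\Omega(0)=0$. Let $s=|z-y_0|$. Where $|y-z|<s$, replace $\Omega(y-y_0)$ by the constant $\Omega(z-y_0)$, with error $O(|y-z|/s)$. Elsewhere replace it by $\Omega(y-z)$, with error $O(s/|y-z|)$. These errors contribute $O(1)$. So does replacing the disc by its tangent half-plane at $z$, and the sum by an integral. In polar coordinates about $z$, each remaining term has angular factor $e^{-2i\vartheta}$ or $e^{-4i\vartheta}$, which integrates to zero over a half circle.

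Hence $\sigma_H(z)-\sigma_{r_1}(z)=O(1)$. Both $H/\sqrt r$ and $r/r_1$ are bounded by powers of $\log r$, so Lemma~\ref{slow} completes the proof.
\end{proof}

\section{The Shape of the Aggregate}\label{sec:shape}

Apply Propositions~\ref{smallscales} and~\ref{largescales} at the $O(r^{d-1})$ points of a $1$-net of the sphere of radius $r$. By Lemma~\ref{slow}, with probability at least $1-e^{-\log^2r}$ we have
\begin{equation}\label{good}
|\sigma_H(z)|\leq C\log\log r\qquad\text{whenever }||z|-r|\leq3\Lambda\text{ and }1\leq H\leq\Lambda.
\end{equation}
We show that \eqref{good} implies both inclusions of Theorem~\ref{main}. The almost sure statement then follows from the Borel--Cantelli lemma.

\begin{proof}[Proof of Theorem~\ref{main}, Inner Estimate]
Let $x$ be a site with $C\leq s=r-|x|\leq\Lambda$. By (A), \eqref{good}, and Lemma~\ref{inside} with $z=r\hat x$ and $H=s$,
\[ u(x)\geq ds^2-Cs\log\log r. \]
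This is positive, so that $x\in A_n$, once $s$ exceeds a constant multiple of $\log\log r$. Sites with $s>\Lambda$ are covered by \eqref{logbound}. Thus $\din\leq C\log\log r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, Outer Estimate]
We may assume that $\dout$ exceeds a large constant. Choose $x\in A_n$ with $|x|=r+\dout$, and let $z$ be a site nearest to $(r+2\dout)\hat x$. By (B), the ball $B(x,\dout/2)$ contains at least $c\,\dout^d$ occupied sites. At each of them $\mu=-1$ and $P_z\geq c\,\dout^{1-d}$. Lemma~\ref{outside} gives
\[ \sigma_1(z)\geq c\,\dout-C(1+\din). \]
By \eqref{good} and the inner estimate, $\dout\leq C\log\log r$.
\end{proof}

\section{Lower Bound}\label{sec:lower}

We exhibit small patterns of initial rotors that displace the boundary, whatever the rotors elsewhere may be. Let $(\varepsilon_j)_{j\in\Z}$ be the $2d$-periodic sequence of directions of the mechanism in Theorem~\ref{lower}. Define $\pi_0=0$ and $\pi_j=\pi_{j-1}+\varepsilon_j$. Say that the rotor at $y$ \emph{starts at $j$} if $\rho_y=(\varepsilon_{j+1},\ldots,\varepsilon_{j+2d})$. In this case
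\begin{equation}\label{chord}
b(y)=\pi_{j+u(y)}-\pi_j.
\end{equation}

\begin{lemma}\label{vertex}
There are an index $j_*$ and a nonempty open cone $\mathcal C\subset\R^d$, of aperture depending only on $d$, such that $\xi\cdot(\pi_j-\pi_{j_*})\geq c|\xi|$ whenever $\xi\in\mathcal C$ and $j\not\equiv j_*\pmod{2d}$.
\end{lemma}

\begin{proof}
The $\pi_j$ are vertices of a unit cube, so it suffices to find one that occurs only once per period. Choose $i<i'$ with $\pi_i=\pi_{i'}$ and $i'-i$ minimal, and let $j_*=i+1$. Then $-\varepsilon_{j_*}$ occurs with an index in $(j_*,i']$. Suppose $\pi_j=\pi_{j_*}$ with $j_*<j<j_*+2d$. By minimality $j>i'$. So the directions with indices in $(j_*,j]$ include $-\varepsilon_{j_*}$ but not $\varepsilon_{j_*}$. They cannot sum to zero, a contradiction.
\end{proof}

Let $m=2\log\log r$ and $H=(\log r)^{1/(2d)}$. Call a site $z$ \emph{eligible} if $||z|-r-2m|\leq\sqrt d$ and $\frac13\leq\hat z_1^2\leq\frac23$. Say that there is a \emph{$\pm$ pattern} at $z$ if the rotor at each $y$ with $0<|y-z|<H$ starts at an index $j$ minimizing $\pm\pi_j\cdot K_z(y)$.

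\begin{lemma}\label{pattern}
Suppose $\din,\dout\leq m$. If there is a $\pm$ pattern at an eligible site $z$, then
\[ \pm\big(\sigma_1(z)-\sigma_H(z)\big)\geq c\log H. \]
\end{lemma}

\begin{proof}
The left side is the sum of $\pm b(y)\cdot K_z(y)$ over $0<|y-z|<H$. By \eqref{chord}, every term is nonnegative. As $\theta$ ranges over the hemisphere $\theta\cdot\hat z<0$, the vector $K_z$ in \eqref{sigma} takes every direction except $-\hat z$. So there is a cone $\mathcal C'$ with vertex $z$ and aperture at least $c$, on which $\theta\cdot\hat z\leq-c$ and $\pm K_z\in\mathcal C$. By Lemma~\ref{vertex}, each $y\in\mathcal C'\cap B(z,H)$ with $2d\nmid u(y)$ contributes at least $c|y-z|^{-d}$.

It therefore suffices to find a constant $k$ such that every ball $B(x,k)$, centered at a site $x\in\mathcal C'$ with $\sqrt H\leq|x-z|\leq H$, contains a site where $2d\nmid u$. Suppose instead that $2d\mid u$ throughout $B(x,k)$. Then $\beta^e=0$ on this ball. Write $\nabla_1^2$ for the centered second difference in direction $e_1$. Since $r-|x|\geq c\sqrt H$, equations \eqref{rep} and \eqref{shell} give
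\[ \nabla_1^2v(x)=O(1/k),\qquad\nabla_1^2(g*\mu)(x)=O(m/\sqrt H)=o(1). \]
By (A), the function $\bar u-|\cdot|^2-ng$ is harmonic with bounded oscillation on $B(x,c\sqrt H)$. Its second differences at $x$ are $o(1)$ by \eqref{interior}. Hence
\[ \nabla_1^2\bar u(x)=2d\,Q_{11}(x)+o(1)=2d\,\hat z_1^2+o(1). \]
So the integer $\nabla_1^2u(x)/2d$ equals $\hat z_1^2+O(1/k)+o(1)$. This is impossible for large $k$ and $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Choose $\floor{\sqrt r}$ pairs $(z_+,z_-)$ of eligible sites with $|z_+-z_-|\leq3H$, such that all the balls $B(z_\pm,H)$ are disjoint. Each pair independently carries a $+$ pattern at $z_+$ and a $-$ pattern at $z_-$ with probability at least $p^{CH^d}=r^{-o(1)}$, where $p>0$ depends on the law. For large $r$, the probability that no pair does so is at most $\exp(-r^{1/3})$. By the Borel--Cantelli lemma, almost surely there is such a pair for every large $n$.

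We may assume that $\rout-\rin\leq\log\log r$. Since $\#A_n=n$, we have $\rin\leq r+C$ and $\rout\geq r-C$. Hence $\din+\dout\leq\rout-\rin+C\leq m$. By Lemma~\ref{slow}, $\sigma_H(z_+)-\sigma_H(z_-)=O(1)$. Lemmas~\ref{pattern} and~\ref{outside} now give
\[ c\log H-C\leq\sigma_1(z_+)-\sigma_1(z_-)\leq C(1+\din+\dout). \]
Since $\log H=\frac1{2d}\log\log r$, the theorem follows.
\end{proof}

\section{Concluding Remarks}

We do not know whether the symmetry hypothesis in Theorem~\ref{main} can be removed for $d\geq3$. It is used only in section~\ref{sec:symmetric}. Its planar substitute, Lemma~\ref{cell}, rests on the linearity of \eqref{hodograph}, which fails in higher dimensions.

Theorem~\ref{lower} shows that at least one of the errors $r-\rin$ and $\rout-r$ is bounded below by a constant multiple of $\log\log r$. We have not shown this for each error separately. Nor do we know whether $(\rout-\rin)/\log\log r$ converges.

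Finally, it would be interesting to extend Theorem~\ref{main} to the random stacks simulated in \cite{FL}. The proofs of Lemmas~\ref{jump} and~\ref{monotone} use the periodicity in \eqref{counts}, and for those stacks it holds only in law.

\end{document}
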